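\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\title{Radiation fields on extremal Kerr spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{2}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We construct a scattering theory for the wave equation on the extremal Kerr black hole, with no symmetry assumption on the solution and no loss of derivatives. The radiation field has one component on the event horizon and one on null infinity. We prove that it is an isomorphism from the $b$-Sobolev space $H^{1/2}\times H^{-1/2}$ of Cauchy data onto the space of all fields with half a derivative along the null generators. No other weighted $b$-Sobolev space admits such a theory, and in particular the finite energy scattering theory of subextremal Kerr fails at extremality. We also find a correction to the energy, supported near the horizon, which restores it.
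\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which radiation fields arise from solutions of the wave equation on a maximally rotating black hole, and we recover each solution, with its exact regularity, from its radiation field. In the language of scattering theory, we prove existence and uniqueness of scattering states and asymptotic completeness on extremal Kerr.

Friedlander's radiation field \cite{Fr} records the profile of a wave at null infinity. On Minkowski space it is a translation representation of the wave group in the sense of Lax and Phillips \cite{LP}. On a black hole exterior it acquires a second component on the event horizon. Baskin and Wang \cite{BW} proved that on Schwarzschild the two components together preserve the energy norm. They left the range undetermined, and pointed out that their identity depends on the background being static. Nicolas \cite{Ni} showed that the range is the full space of finite energy fields; see \cite{Di,DK} for earlier formulations by wave operators. On a rotating black hole the conserved energy is indefinite, and waves can be amplified (superradiance). Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS2} proved that the radiation field is nonetheless an isomorphism of finite energy spaces when $|a|<M$. The remaining case $|a|=M$ is our subject.

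We normalize $M=1$ and take $a>0$. Let $\Delta=r^2-2r+a^2=(r-r_+)(r-r_-)$. In Boyer--Lindquist coordinates on $\R_t\times(r_+,\infty)_r\times\Sph_{\theta,\varphi}$, the wave equation is $L_au=0$, where
\[
L_a=\pd_r\Delta\pd_r-\Delta^{-1}\big((r^2+a^2)\pd_t+a\pd_\varphi\big)^2
+\Delta_{\Sph}+2a\pd_t\pd_\varphi+a^2\sin^2\theta\,\pd_t^2 .
\]
Now let $a=1$, so that $r_\pm=1$, and put $x=r-1=e^s$. The surface $\{t=0\}$ is the cylinder $\R_s\times\Sph$, with measure $ds\,d\sigma$. As Cauchy data we use
\[
f=ru,\qquad g=\frac{r^2+1}{rx}\big((r^2+1)\pd_t+\pd_\varphi\big)u-\frac xr\big(\pd_\varphi+\sin^2\theta\,\pd_t\big)u .
\]
Invariantly, $rg\,ds\,d\sigma$ is the normal derivative of $u$ times the induced volume form. We set
\[
\cH=H^{1/2}(\R\times\Sph)\times H^{-1/2}(\R\times\Sph).
\]
These ordinary Sobolev spaces on the cylinder are the $b$-Sobolev spaces of the initial surface.

Let $r_*$ and $\tilde r$ be the primitives of $(r^2+a^2)/\Delta$ and $a/\Delta$ that vanish at $r=3$. For smooth, compactly supported data, the forward radiation field is $\cR_+u=(F_H,F_I)$, where
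\begin{align*}
F_H(\tau,\theta,\varphi)&=\lim_{r\to1}\,ru(\tau-r_*,r,\theta,\varphi-\tilde r),\\
F_I(\tau,\theta,\varphi)&=\lim_{r\to\infty}ru(\tau+r_*,r,\theta,\varphi+\tilde r).
\end{align*}
(We omit the customary time derivative.) The backward radiation field $\cR_-u$ is defined by changing the signs of $r_*$ and $\tilde r$. Write $\hat F(\omega,m)\in L^2(\Sph)$ for the component of $F$ proportional to $e^{-i\omega\tau+im\varphi}$, normalized unitarily. Let $\cX$ be the weighted $L^2$ space of pairs $(\hat F_H,\hat F_I)$ with norm
\[
\|(F_H,F_I)\|_{\cX}^2=\sum_m\int_\R\Big(|2\omega-m|\,\|\hat F_H\|^2+|\omega|\,\|\hat F_I\|^2\Big)d\omega .
\]
The horizon is generated by $2\pd_\tau+\pd_\varphi$ and null infinity by $\pd_\tau$, so this is the $\dot H^{1/2}$ norm along the generators. Our main result is the following.

\begin{theorem}\label{thm:main}
On extremal Kerr, $\cR_+$ and $\cR_-$ extend to bounded isomorphisms of $\cH$ onto $\cX$. In particular,
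\[
C^{-1}\|(f,g)\|_{\cH}\le\|\cR_\pm u\|_{\cX}\le C\|(f,g)\|_{\cH},
\]
and the wave group on $\cH$ is uniformly bounded and conjugate to the group of translations on $\cX$.
\end{theorem}

Norms of order $1/2$ are familiar as one-particle norms in quantum field theory (see, e.g., \cite{DK}). Here they are forced by the geometry.

\begin{theorem}\label{thm:only}
Let $\alpha\in\R$, and let $w(s)>0$ be smooth, with all derivatives of $\log w$ of positive order bounded. If the wave group of extremal Kerr is bounded, uniformly in $t\in\R$, in the norm $\|wf\|_{H^\alpha}+\|wg\|_{H^{\alpha-1}}$, then $\alpha=1/2$ and $w$ is bounded above and below by positive constants.
\end{theorem}

Let $E(u)$ be the energy on $\{t=0\}$ associated with the timelike vector field $\pd_t+(r^2+1)^{-1}\pd_\varphi$. This is the counterpart of the norm used in \cite{DRS2}. It is covered by Theorem~\ref{thm:only} with $\alpha=1$, so it is not equivalent to any translation invariant norm of the radiation field. One additional term repairs this. Fix a smooth $\chi(s)$ equal to $1$ for $s\le0$ and to $0$ for $s\ge1$, and let $(f_m,g_m)$ be the azimuthal components of the data. Let $\cH_E$ be the completion of $C_c^\infty\times C_c^\infty$, and $\cX_E$ the weighted $L^2$ space, for the norms
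\begin{align*}
\|u\|^2_{\cH_E}&=E(u)+\sum_m|m|\,\|(\chi f_m,\chi g_m)\|_{\cH}^2,\\
\|(F_H,F_I)\|^2_{\cX_E}&=\sum_m\int_\R(|\omega|+|m|)|2\omega-m|\,\|\hat F_H\|^2d\omega+\|\pd_\tau F_I\|^2_{L^2(\R\times\Sph)}.
\end{align*}

\begin{theorem}\label{thm:energy}
The maps $\cR_\pm$ extend to bounded isomorphisms of $\cH_E$ onto $\cX_E$. The conserved energy $E_T$ associated with $\pd_t$ is radiated completely:
\begin{equation}\label{eq:ET}
E_T(u)=\sum_m\int_\R\Big(\omega(2\omega-m)\|\hat F_H\|^2+\omega^2\|\hat F_I\|^2\Big)d\omega .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:S}
The scattering operator $\cR_+\cR_-^{-1}$ is a bounded isomorphism of $\cX$ and of $\cX_E$. If $u\in\cH$ has vanishing radiation field on both horizons, or on both null infinities, then $u=0$.
\end{corollary}

The closest earlier result is due to Teixeira da Costa \cite{TdC}. She proved mode stability for extremal Kerr, and bounded the reflection and transmission coefficients on compact sets of frequencies that avoid $\omega=0$ and the superradiant threshold $2\omega=m$. Aretakis \cite{Ar} proved decay for axisymmetric solutions, which do not see superradiance. Gajic \cite{Ga} found the late time behavior of individual azimuthal modes under an a priori integrability hypothesis. Fang, Giorgi and Wan \cite{FGW} proved decay without symmetry on extremal Kerr--Newman with $|a|\ll M$. On extremal Reissner--Nordstr\"om, which is static, a scattering theory was constructed by Angelopoulos, Aretakis and Gajic \cite{AAG}.

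The proof has two main steps. The first is a bound for superradiant amplification that holds up to the threshold (Proposition~\ref{prop:T}). It uses Whiting's transform \cite{Wh,SR,TdC}, in the interpretation as a Fourier transform due to Petersen and Vasy \cite{PV}. What we add is that the estimate can be reduced to a connection problem between two regular singular points, and that this problem degenerates neither at extremality nor at the threshold.

The second step passes from single frequencies to Cauchy data without loss. No Killing field is timelike in a full exterior neighborhood of the horizon. However, each interval of small fixed length in $s$ has a timelike Killing field of its own, and we separate positive from negative frequencies with respect to it. (Finitely many such fields are used in the boundedness proof of \cite{DRS1}; we need infinitely many.) The local notions of positive frequency disagree with those at the two ends essentially only through tunnelling, and we show that the disagreements can be summed. No estimate at the trapped set is required.

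Section~\ref{sec:ends} describes the scaling structure of the two ends, and Section~\ref{sec:ode} contains the estimates for the radial equation. In Section~\ref{sec:exist} we express the radiation field in terms of modes; this is the only place where the subextremal theory is used, and only qualitatively. Theorem~\ref{thm:main} is proved in Section~\ref{sec:iso}, and the other results in Section~\ref{sec:energy}.

\subsection{Notation}
Unless stated otherwise, the constants in $\lesssim$ and $\approx$, and the positive constants $c,C$, are independent of the solution, the frequencies and $a$. We write $\cD$ for the space of solutions of $L_1u=0$ with smooth, compactly supported data. It is invariant under time translations, rotations about the axis, and Carter's operator $\Delta_{\Sph}+\sin^2\theta\,\pd_t^2$. We identify a solution with its data, so that $\chi(s)u$ is the solution with data $(\chi f,\chi g)$. The Hermitian form
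\[
q(u,v)=\frac i2\int\big(g_u\bar f_v-f_u\bar g_v\big)\,ds\,d\sigma
\]
is conserved, and it identifies $\cH$ with its dual:
\begin{equation}\label{eq:dual}
\|u\|_{\cH}\approx\sup\{|q(u,v)|:v\in\cD,\ \|v\|_{\cH}\le1\}.
\end{equation}
The symbols $\bullet$ and $\circ$ stand for one of the two ends, $H$ (horizon) or $I$ (infinity). When they occur together they denote opposite ends.

\section{The two ends}\label{sec:ends}

In this section $a=1$. We show that the equation looks uniformly the same on every short interval in $s$. Put
\[
\rho=x/r^2\approx e^{-|s|},\qquad h=(r^2+1)^{-1}.
\]
Fix $s_0$, mark values at $s_0$ by a subscript $0$, and let $t'=\rho_0t$ and $\varphi'=\varphi-h_0t$. As $s_0\to-\infty$ this is the near-horizon scaling of \cite{BH}. With $\pd_t=\rho_0\pd_{t'}-h_0\pd_{\varphi'}$ we have
\begin{align*}
L_1=x^{-1}\pd_sx\pd_s&-\Big(\frac{(r^2+1)\rho_0}{x}\pd_{t'}+\frac{r_0^2-r^2}{x(r_0^2+1)}\pd_{\varphi'}\Big)^2\\
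&+\Delta_{\Sph}+2\pd_t\pd_{\varphi'}+\sin^2\theta\,\pd_t^2 .
\end{align*}
Write $(x/x_0)L_1=\pd_\alpha G^{\alpha\beta}\pd_\beta$, the divergence being taken with respect to $dt'ds\,d\sigma$. For $|s-s_0|\le1$ the tensor $G$ is bounded with all derivatives, uniformly in $s_0$, and $-G^{00}\approx1$. The coefficient of $\pd_{\varphi'}^2$ at $s=s_0$ is $(1-h_0\sin^2\theta)^2/\sin^2\theta$, and $h_0\le1/2$. Hence there is $\delta_0>0$ such that the spatial part of $G$ is uniformly positive definite for $|s-s_0|\le\delta_0$. The canonical data of this operator are
\begin{equation}\label{eq:canon}
\big(u,-G^{0\beta}\pd_\beta u\big)=r_0^{-1}\big((r_0/r)f,\ (r/r_0)g\big).
\end{equation}

At $s_0$ we have $\pd_t+h\pd_\varphi=\rho_0\pd_{t'}$. Thus $E(u)\approx\int(\rho|g|^2+x|\nabla u|^2)\,ds\,d\sigma$, where $\nabla$ is the gradient on the cylinder. Hardy's inequality $\int x|u|^2ds\le4\int x|\pd_su|^2ds$ gives
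\begin{equation}\label{eq:E}
E(u)\approx\|\rho^{1/2}f\|_{H^1}^2+\|\rho^{1/2}g\|_{L^2}^2 .
\end{equation}

Let $\zeta\in C_c^\infty(\R)$ be real, even and equal to $1$ near $0$. For $u\in\cD$ define a truncated Hilbert transform along the Killing field $\pd_{t'}$ by
\[
\Theta_{s_0}u=\frac i\pi\,\mathrm{p.v.}\!\int\frac{\zeta(t')}{t'}\,u\big(t+t'/\rho_0,r,\theta,\varphi+h_0t'/\rho_0\big)\,dt'\in\cD .
\]
This operation multiplies $e^{-i\omega t+im\varphi}$ by $\Theta((\omega-mh_0)/\rho_0)$, where $\Theta$ is real and bounded, and $\Theta(z)-\sgn z$ decreases rapidly as $|z|\to\infty$.

\begin{lemma}\label{lem:hilbert}
Let $0<\delta\le\delta_0/4$, and let the support of $\zeta$ be small depending on $\delta$. If the data of $u$ are supported in $|s-s_0|\le\delta$, then those of $\Theta_{s_0}u$ are supported in $|s-s_0|\le2\delta$, and $\|\Theta_{s_0}u\|_{\cH}\lesssim\|u\|_{\cH}$ uniformly in $s_0$.
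\end{lemma}

\begin{proof}
The support statement is finite speed of propagation. Take $0\le\psi(s)\le1$ equal to $1$ for $|s-s_0|\le3\delta$ and supported in $|s-s_0|<4\delta$. Let $\tilde G=\psi G+(1-\psi)G_\flat$, where $G_\flat$ is the dual product metric of $\R_{t'}\times\R_s\times\Sph$. We may compute $\Theta_{s_0}u$ using the equation $\pd_\alpha\tilde G^{\alpha\beta}\pd_\beta u=(1-\psi)u$. Its conserved energy is uniformly equivalent to the squared norm of the canonical data in $H^1\times L^2$. By the spectral theorem, the corresponding Hilbert transform is bounded on that space. It is symmetric for the conserved Hermitian form of the equation, so it is also bounded on $L^2\times H^{-1}$. Interpolate and use \eqref{eq:canon}.
\end{proof}

\section{The radial equation}\label{sec:ode}

In this section we estimate separated solutions. We allow $1/2\le a\le1$, since we will later pass to the limit $a\to1$. Put
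\[
x=r-r_+=e^s,\qquad d=r_+-r_-,\qquad X=x+d,\qquad\text{so that }\Delta=xX.
\]

For $\omega\in\R$ and $l\ge|m|$, let $S_{lm}$ and $\lambda$ be the normalized eigenfunctions and the eigenvalues of $-\Delta_{\Sph}-2am\omega+a^2\omega^2\sin^2\theta$ on functions proportional to $e^{im\varphi}$. The eigenvalues are simple. Since the quadratic form is $\|\pd_\theta S\|^2+\|(m/\sin\theta-a\omega\sin\theta)S\|^2$, the min-max principle gives
\begin{equation}\label{eq:lambda}
\big|\sqrt\lambda-\sqrt{l(l+1)}\big|\le|\omega| .
\end{equation}
With $N=1+l+|\omega|$ we have $\|S_{lm}\|_{H^j}\lesssim N^j$ for $j=0,1,2$. The function $e^{-i\omega t}R(r)S_{lm}$ solves the wave equation when
\begin{equation}\label{eq:radial}
(\Delta R')'+(K^2/\Delta-\lambda)R=0,\qquad K=(r^2+a^2)\omega-am .
\end{equation}
Let $k=K(r_+)=2r_+\omega-am$. We always assume $\omega k\ne0$, and we set $\epsilon_H=\sgn k$ and $\epsilon_I=\sgn\omega$. The frequency is \emph{superradiant} if $\omega k<0$. In that case $l\ge1$ and $|\omega|\le|m|/2\le l/2$.

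Let $\Phi=\omega r_*-m\tilde r$, so that $\Phi'=K/\Delta$. The Liouville--Green theorem \cite[Chapter 6]{Ol}, applied in the variable $\int dr/\Delta$, gives solutions
\[
R_H=|K|^{-1/2}e^{-i\Phi}(1+O(x)),\qquad R_I=|K|^{-1/2}e^{i\Phi}(1+O(1/r))
\]
at the respective ends. They satisfy $\Delta R_H'=-iKR_H$ and $\Delta R_I'=iKR_I$ up to the same relative errors. The errors are locally uniform in the parameters, so $R_H$ and $R_I$ depend continuously on $a$, up to and including $a=1$.

Every solution can be written as $R=c_\bullet R_\bullet+c_\bullet^-\bar R_\bullet$. We call $c_\bullet$ and $c_\bullet^-$ its \emph{future} and \emph{past amplitudes} at the end $\bullet$, and we put $A_\bullet=|c_\bullet|^2+|c^-_\bullet|^2$. The flux $J=\im(\bar R\Delta R')$ is constant, so
\begin{equation}\label{eq:flux}
J=\epsilon_I(|c_I|^2-|c_I^-|^2)=-\epsilon_H(|c_H|^2-|c_H^-|^2).
\end{equation}
The Wronskian $W=\Delta(R_HR_I'-R_H'R_I)$ equals $2i\epsilon_\bullet$ times the past amplitude of $R_\circ$ at $\bullet$. We call $\cT=4/|W|^2$ the transmission coefficient. By \eqref{eq:flux}, $\cT\le1$ when $\omega k>0$.

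\subsection{A single barrier}
The function $y=X^{1/2}R$ satisfies $J=\im(\bar yy_s)$ and
\[
y_{ss}+py=0,\qquad p=Q^2-\frac{\lambda x}{X}-\frac14+\frac{d^2}{4X^2},\qquad Q=\frac KX=\omega X+2\omega r_-+\frac{k_-}{X},
\]
where $k_-=k-2\omega d$. Let $\mu=N+|\omega|X+|k|/X$. Since $|\omega k_-|\lesssim N^2$, we have
\[
\mu\approx N+|Q|,\quad p=Q^2+O(N^2),\quad|Q_s|\lesssim\mu,\quad|p_s|+|p_{ss}|\lesssim\mu^2x/X .
\]
Fix $C_0$ so large that $p\approx\mu^2$ and $\sgn Q=\epsilon_\bullet$ on the \emph{wave zones} $Z_\bullet$, defined by
\[
Z_H=\{|k|/X\ge C_0N\},\qquad Z_I=\{|\omega|X\ge C_0N\}.
\]
The first may be empty if $d>0$. Expanding in powers of $X$ gives
\[
X^2\pd_Xp=2\omega^2X^3+4\omega^2r_-X^2+\mathrm{const}-(2k_-^2+d^2/2)/X,
\]
which is strictly increasing. So $p$ first decreases and then increases, where the first range may be empty. Also $p>0$ near both ends. Let $(s_-,s_+)$ be the interval on which $p<0$. If there is none, let $s_-=s_+\in[-\infty,\infty)$ be the point where $p$ is least.

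\begin{lemma}\label{lem:barrier}
Every solution has the following properties.
\begin{enumerate}
\item[(a)] On $Z_\bullet$ we have $\mu|y|^2+\mu^{-1}|y_s|^2\approx A_\bullet$.
\item[(b)] $|y_s|^2\lesssim\mu A_H$ for $s\le s_-$, and $|y_s|^2\lesssim\mu A_I$ for $s\ge s_+$. If $s_-\le s_1\le s\le s_2\le s_+$, then $|y_s(s)|^2\le|y_s(s_1)|^2+|y_s(s_2)|^2$.
\item[(c)] If $-p\ge\beta^2$ on $[s_1,s_2]$, and both $\beta(s-s_1)$ and $\beta(s_2-s)$ are $\gtrsim1$, then
\[
\beta|y(s)|+|y_s(s)|\lesssim N^{1/2}\big(A_H^{1/2}e^{-\beta(s-s_1)}+A_I^{1/2}e^{-\beta(s_2-s)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $p^{1/2}|y|^2+p^{-1/2}|y_s+p_sy/(4p)|^2$ tends to $2A_\bullet$ at the end $\bullet$. Its logarithmic derivative is $O(|p_{ss}|p^{-3/2}+p_s^2p^{-5/2})$, and the integral of this over $Z_\bullet$ is $\lesssim\int_{Z_\bullet}dX/(X\mu)\lesssim1$. This proves (a).

The function $|y_s|^2+p|y|^2$ has derivative $p_s|y|^2$, so it decreases as we move from either end to $s_\pm$. At the inner edge of $Z_\bullet$ it is $\lesssim NA_\bullet$ by (a). If $Z_H$ is empty, its limit at $s=-\infty$ is $2|k|A_H/d\lesssim NA_H$. This gives the first two bounds in (b).

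Let $v$ be the real or imaginary part of $y$. On $[s_-,s_+]$ the product $vv_s$ is nondecreasing and $(v_s^2)_s=2|p|vv_s$. So $|v_s|$ first decreases and then increases, which completes (b). If $vv_s\ge0$ at $s$, comparison with $v_{ss}=\beta^2v$ gives
\[
|v_s(s_+)|\ge|v_s(s_2)|\ge\big(\beta|v(s)|+|v_s(s)|\big)\sinh\beta(s_2-s).
\]
If $vv_s\le0$ at $s$, we argue to the left instead. Since $\mu(s_\pm)\approx N$, (c) follows.
\end{proof}

Apply (c) to $R_I$, for which $|J|=A_I=1$ and $A_H\le1+|W|^2/2$. If $\beta\gtrsim N$ and we take $s=s_2-C/\beta$ with $C$ large, then $1\le|y||y_s|$ yields $1+|W|\gtrsim e^{\beta(s_2-s_1)}$. Thus
\begin{equation}\label{eq:tunnel}
\cT\lesssim e^{-2\beta(s_2-s_1)}\quad\text{if $-p\ge\beta^2\gtrsim N^2$ on $[s_1,s_2]$ and $\beta(s_2-s_1)$ is large.}
\end{equation}

When $a=1$, a barrier is present wherever $Q$ is small. In that case
\[
p=Q^2-\nu^2,\qquad Q=\omega x+2\omega+k/x,\qquad\nu=(\lambda+1/4)^{1/2}\ge l+1/2-|\omega| .
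\]
If $|Q(s_0)|\le\eta N$, then $|\omega-mh_0|\le\eta N$. So $|\omega|\le l/2+\eta N$, and $\nu\ge N/4$ for small $\eta$. Since $|Q_s|\lesssim N+|Q|$, there are $\eta,\delta_1>0$ such that
\begin{equation}\label{eq:gap}
|Q(s_0)|\le\eta N\quad\Longrightarrow\quad-p\gtrsim N^2\ \text{ for }|s-s_0|\le2\delta_1\qquad(a=1).
\end{equation}

\subsection{Superradiance}

\begin{proposition}\label{prop:T}
For each $m$ there is $C_m$ such that $\cT\le C_m$ for all $a\in[1/2,1]$ and all $\omega,l$. For $a=1$ and superradiant frequencies, $\cT\lesssim e^{-cN}$ uniformly in $m$.
\end{proposition}

\begin{proof}
At a superradiant frequency $Q$ has a zero. So the second claim follows from \eqref{eq:tunnel} and \eqref{eq:gap} for large $N$, and from the first claim for bounded $N$.

For the first claim fix $m$. By symmetry we may assume $\omega>0>k$. For $x\ge2$, \eqref{eq:lambda} gives $p\le Q^2-l^2/8$. We have $|Q|\le l/4$ on $2\le x\le4$ if $l$ is large, and on $C|m|\le x\le1/(C\omega)$ if $\omega$ is small. In both cases \eqref{eq:tunnel} applies. It remains to bound $|W|$ from below when $l$ is bounded and $\omega$ is bounded away from zero. The parameters $k$ and $d$ may be arbitrarily small, but by continuity we may assume $d>0$.

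Let $w=e^{i\Phi}\bar R_H$ for $x>0$, and $w=0$ for $x<0$. Then
\begin{equation}\label{eq:w}
(\Delta w'-2iKw)'+iK'w-\lambda w=0 .
\end{equation}
For small $x>0$, $w$ is $x^{2ik/d}$ times an analytic function, and $\Delta w'-2iKw=O(x)$. So \eqref{eq:w} holds in distributions on all of $\R$. As $x\to\infty$,
\[
w=x^{-1}(b_0+\cdots)+e^{2i\omega x}x^{4i\omega-1}(b_1+\cdots),
\]
where the dots are classical symbols of order $-1$. By \eqref{eq:flux},
\begin{equation}\label{eq:b}
\omega|b_1|^2=|W|^2/4,\qquad\omega|b_0|^2=1+|W|^2/4 .
\end{equation}

The function $v(\xi)=\int e^{-i\xi x}w\,dx$ is holomorphic in the lower half-plane and smooth up to $\R\setminus\{0,2\omega\}$. Since $\Delta=x^2+dx$ and $K=\omega x^2+\omega(2+d)x+k$, it satisfies
\begin{equation}\label{eq:v}
(Pv')'-i(2Bv'+B'v)+(2k\xi-\lambda)v=0,\quad P=\xi(\xi-2\omega),\quad B=\frac d2P-2\omega\xi .
\end{equation}
The current $j=P\im(\bar vv')-B|v|^2$ is therefore constant on $(2\omega,\infty)$. As $\xi\to+\infty$ we have $v=O(\xi^{-1})$, $v'=O(\xi^{-2})$ and $B>0$. Hence $j\le0$.

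The point $2\omega$ is a regular singular point of \eqref{eq:v}, with exponents $0$ and $-4i\omega$. To its right,
\[
v=\gamma_0v_0+\gamma_1(\xi-2\omega)^{-4i\omega}v_1,
\]
with $v_0,v_1$ analytic and equal to $1$ at $2\omega$. Letting $\xi\downarrow2\omega$ gives $j=4\omega^2(|\gamma_0|^2-|\gamma_1|^2)$. Only the term $b_1e^{2i\omega x}x^{4i\omega-1}$ of $w$ makes $v$ discontinuous at $2\omega$, and computing its Fourier transform gives $\gamma_1$. We obtain
\[
|\gamma_0|\le|\gamma_1|=e^{2\pi\omega}|\Gamma(4i\omega)|\,|b_1| .
\]

Now continue $v$ through the lower half-plane to the regular singular point $0$, where both exponents vanish. There $\xi v'\to-b_0$. This limit is a linear function of $(\gamma_0,\gamma_1)$. By Frobenius' method, its coefficients are continuous functions of $(\omega,d,k,\lambda)\in(0,\infty)\times\R^3$, \emph{including} at $d=0$ and $k=0$. Our parameters lie in a compact subset of this set, so $|b_0|\le C_m|b_1|$. By \eqref{eq:b}, $|W|$ is bounded below.
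\end{proof}

\subsection{Normalized modes}
We may now define $Y_\bullet$ to be the complex conjugate of $2i\epsilon_\bullet R_\circ/W$. It has future amplitude $1$ at $\bullet$ and $0$ at $\circ$. It equals $\bar R_\circ$ times a constant of modulus $\cT^{1/2}$, and it has $A_\bullet\le2+\cT$ and $A_\circ=\cT$.

For $a=1$ put $\kappa_H=|k|$ and $\kappa_I=|\omega|$. We write $\kappa=\kappa_H$ when $s\le1$ and $\kappa=\kappa_I$ when $s\ge-1$, either choice being allowed in the overlap. Then $\mu\approx N+\kappa/\rho$. Let $\Lambda=1+\log_+(\rho/\kappa)$.

\begin{lemma}\label{lem:modes}
Let $a=1$ and $y=x^{1/2}Y_\bullet$.
\begin{enumerate}
\item[(a)] $\mu|y|+|y_s|\lesssim N^2\mu^{1/2}\Lambda$ everywhere.
\item[(b)] If $|Q(s_0)|\le\eta N$, then $\mu|y|+|y_s|\lesssim e^{-cN}$ for $|s-s_0|\le\delta_1$.
\item[(c)] Where $\sgn Q=-\epsilon_\bullet$, (a) holds with an additional factor $e^{-cN}$.
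\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:T}, $A_H+A_I\lesssim1$. Lemma~\ref{lem:barrier} gives $|y_s|^2\lesssim\mu$ everywhere, and it gives (a) on the wave zones. Any other point lies within $C(\Lambda+\log N)$ of the wave zone on its side, and $\mu\approx N$ in between. Integrating $y_s$ proves (a). Part (b) follows from \eqref{eq:gap} and Lemma~\ref{lem:barrier}(c).

In (c) the frequency is superradiant, and $s$ lies between the zero $s_*$ of $Q$ and the end $\circ$. We have $A_\circ\lesssim e^{-cN}$, and $y,y_s$ are $O(e^{-cN})$ at $s_*$. So Lemma~\ref{lem:barrier}(b) gives $|y_s|^2\lesssim e^{-cN}\mu$ between $s_*$ and that end. Integrate $y_s$ as in (a), starting from $s_*$ if the path used there would cross it.
\end{proof}

\section{Existence of the radiation field}\label{sec:exist}

In this section we expand solutions in the modes
\[
U_\bullet=(2\pi)^{-1/2}e^{-i\omega t}Y_\bullet(r)S_{lm}
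\]
and identify the coefficients with the radiation field. We abbreviate $\sum_{l,m}\int d\omega$ by $\int_\Omega$, and write $\|c\|^2=\int_\Omega(|c_H|^2+|c_I|^2)$.

We use the following consequence of \cite[Theorems 3.1, 3.2 and Section 5]{DRS1}. \emph{Let $a<1$, let $F$ be smooth and compactly supported in $\{r>r_+\}$, and let $u$ be the retarded solution of $L_au=F$. Then $u$ and its derivatives are square integrable on each set $\{r_1\le r\le r_2\}$ with $r_1>r_+$. For almost every $\omega$, the coefficients of $u$ with respect to $e^{-i\omega t}S_{lm}$ solve the inhomogeneous form of \eqref{eq:radial}, and are multiples of $R_H$ near $r_+$ and of $R_I$ near infinity.}

\begin{proposition}\label{prop:rep}
Let $u\in\cD$ and $c_\bullet[u]=\epsilon_\bullet q(u,U_\bullet)$. Then $\|c[u]\|<\infty$, and for $v\in\cD$,
\begin{equation}\label{eq:rep}
u=\int_\Omega\sum_\bullet c_\bullet[u]U_\bullet,\qquad q(u,v)=\int_\Omega\sum_\bullet\epsilon_\bullet c_\bullet[u]\overline{c_\bullet[v]} .
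\end{equation}
The radiation field exists, and the coefficient of $S_{lm}$ in $\hat F_\bullet$ is $\kappa_\bullet^{-1/2}c_\bullet[u]$. In particular, $\|\cR_+u\|_{\cX}=\|c[u]\|$.
\end{proposition}

\begin{proof}
Suppose first that $u$ has a single azimuthal number $m$. Let $F=L_1(\psi(t)u)$, where $\psi$ rises smoothly from $0$ to $1$ on a bounded interval. Then $F$ has compact support in $\{r>1\}$. For $a$ close to $1$, let $u_a$ be the retarded minus the advanced solution of $L_au=F$. Then $u_1=u$, and $u_a\to u$ locally uniformly as $a\to1$.

For $a<1$, the result just quoted shows that the retarded Green function of \eqref{eq:radial} is $\mathcal G(r,r')=R_H(\min(r,r'))R_I(\max(r,r'))/W$. By the symmetry $(t,\varphi)\mapsto(-t,-\varphi)$, the advanced one is $\bar{\mathcal G}$. Their difference solves \eqref{eq:radial}, and comparing future amplitudes gives
\[
\mathcal G-\bar{\mathcal G}=\frac1{2i}\sum_\bullet\epsilon_\bullet Y_\bullet(r)\bar Y_\bullet(r').
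\]
Hence $u_a=\int_\Omega\sum c_\bullet U_\bullet$, with $c_\bullet=(\epsilon_\bullet/2i)\int F\bar U_\bullet\,dt\,dr\,d\sigma$.

On a compact subset of $\{r>1\}$ we have $|Y_\bullet|\le C_mN^2(1+\log_+|\omega|^{-1})$, uniformly for $a$ near $1$. This follows from Lemma~\ref{lem:barrier} and Proposition~\ref{prop:T} by integrating $y_s$ from $Z_I$. Integrating by parts in $t$ and on the sphere gives, for every $n$,
\begin{equation}\label{eq:rapid}
|c_\bullet|\le C_{n,u}N^{-n}(1+\log_+|\omega|^{-1}).
\end{equation}
By dominated convergence the expansion persists at $a=1$. There Green's formula gives $c_\bullet=\epsilon_\bullet q(u,U_\bullet)$. At $a=1$ the bounds are uniform in $m$, so \eqref{eq:rapid} and the first identity in \eqref{eq:rep} hold for all $u\in\cD$. The second identity follows by pairing with $v$.

Near the end $\bullet$, Lemma~\ref{lem:modes}(a) bounds both $r|Y_H|$ and $r|Y_I|$ by
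\[
CN^2\Lambda(\rho+\kappa_\bullet)^{-1/2}\lesssim N^2\kappa_\bullet^{-1/2}.
\]
By \eqref{eq:rapid} and dominated convergence, we may insert the asymptotics of the modes into the limit defining $F_\bullet$. The past amplitudes come with a factor $e^{\pm2i\Phi}$, so they disappear by the Riemann--Lebesgue lemma. The future amplitudes give the stated formula.
\end{proof}

The same proof describes $\cR_-u$ by the past amplitudes of $c_HY_H+c_IY_I$.

\begin{lemma}\label{lem:dense}
The space $\cR_+\cD$ is dense in $\cX$ and in $\cX_E$.
\end{lemma}

\begin{proof}
Suppose that $(b_H,b_I)$ lies in the dual weighted $L^2$ space and that $\int_\Omega\sum\bar b_\bullet c_\bullet[u]=0$ for all $u\in\cD$. Translating $u$ in $t$ and $\varphi$, we find that $\sum_l\sum_\bullet\bar b_\bullet c_\bullet[u]=0$ for each $m$ and almost every $\omega$. Off one null set this holds for the data $(0,g)$, for all $g$ in a countable dense subset of $C_c^\infty$. By the polynomial bounds on $Y_\bullet$, it then holds for all $g\in C_c^\infty$. Taking $g=g_0(s)S_{lm}$ gives $\sum\epsilon_\bullet b_\bullet Y_\bullet=0$. Since $Y_H$ and $Y_I$ are independent, $b=0$.
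\end{proof}

\section{The radiation field is an isomorphism}\label{sec:iso}

In this section we prove Theorem~\ref{thm:main}. From now on $a=1$.

Fix $\delta\le\min(\delta_0/4,\delta_1/2)$ so small that $Q$ does not vanish on $|s-s_0|\le2\delta$ whenever $|Q(s_0)|\ge\eta N$. Let $s_j=j\delta$ for $j\in\mathbb Z$, and mark values at $s_j$ by a subscript $j$. We take $\kappa_j=\kappa_H$ for $j<0$ and $\kappa_j=\kappa_I$ for $j\ge0$. Using a translation invariant partition of unity, write $u\in\cD$ as a finite sum $\sum u_j$, where the data $(f_j,g_j)$ of $u_j$ are supported in $|s-s_j|\le\delta$. With $E_j=\rho_j\|u_j\|^2_{H^1\times L^2}$ we have
\[
\sum_j\|u_j\|^2_{\cH}\approx\|u\|_{\cH}^2,\qquad\sum_jE_j\approx E(u).
\]

A mode $U=e^{-i\omega t}x^{-1/2}yS_{lm}$ has data
\begin{equation}\label{eq:data}
f_U=\rho^{-1/2}yS_{lm},\qquad g_U=-i\big[(1+r^{-2})Q+\rho(m-\omega\sin^2\theta)\big]f_U .
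\end{equation}
Estimating these locally in $H^1\times L^2$, we get
\begin{equation}\label{eq:pair}
|q(u_j,U)|\lesssim\rho_j^{-1/2}\|u_j\|_{\cH}\sup_{|s-s_j|\le2\delta}\big(\mu|y|+|y_s|\big).
\end{equation}

To sum over $j$ we use the weights
\[
w_j=\kappa_j^{-1/2}\min(\kappa_j/\rho_j,\ \rho_j/\kappa_j)^{1/4},\qquad\text{which satisfy }\rho_j^{-1/2}\Lambda_j\lesssim\mu_jw_j .
\]
Since $\rho_j\approx e^{-\delta|j|}$, Schur's test gives
\begin{equation}\label{eq:schur}
\int_\R\Big(\sum_jw_j\|u_j\|_{\cH}\Big)^2d\omega\lesssim\|u\|^2_{\cH}\qquad\text{for each }m .
\end{equation}
We call a term indexed by $j$ \emph{negligible} if it is $O(N^{-2}w_j\|u_j\|_{\cH})$. Because $\sum_{l,m}(1+l)^{-4}<\infty$, a sum of negligible terms has norm $O(\|u\|_{\cH})$ in $L^2(\Omega)$.

\subsection{The wave zones}
Pieces lying in a wave zone cannot be summed absolutely, and for them we use orthogonality. Let $l\ge1$ and $|\omega|\le l/2$, so that $N\approx l$. Let $[\kappa]$ be the largest power of $2$ not exceeding $\kappa$. We say that $j$ is \emph{remote at} $\circ$ if $s_j$ is on the side of that end and $C_1l\rho_j\le[\kappa_\circ]$. Here $C_1$ is so large that this implies $\{|s-s_j|\le2\delta\}\subset Z_\circ$. If $j$ is remote at neither end, then $\mu_j\approx l$.

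\begin{lemma}\label{lem:remote}
Fix $l\ge1$ and $m$. Let $U=e^{-i\omega t}\bar R_\circ S_{lm}$, and let $\Sigma_\circ(\omega)$ be the sum of $q(u_j,U)$ over all $j$ remote at $\circ$. Then, with all integrals restricted to $|\omega|\le l/2$,
\[
\int|\Sigma_\circ|^2d\omega\lesssim l^C\|u\|_{\cH}^2,\qquad\int_{[\kappa_\circ]=2^n}|\Sigma_\circ|^2d\omega\lesssim l^C2^{-n}E(u).
\]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_\circ$, and note that $\Phi_s=Q$. On $Z_\circ$ put $x^{1/2}\bar R_\circ=|Q|^{-1/2}e^{\pm i\Phi}b$, with the upper sign at the horizon. Then $b$ is bounded by Lemma~\ref{lem:barrier}(a), and $b\to1$ and $b_s/Q\to0$ at the end. The equation becomes
\[
\big(e^{\pm2i\Phi}|Q|^{-1}b_s\big)_s=e^{\pm2i\Phi}Vb,\qquad V=\nu^2|Q|^{-1}-|Q|^{-1/2}\big(|Q|^{-1/2}\big)_{ss},
\]
and $|V|+|V_s|\lesssim l^2/\mu$. Integrating from the end gives $|b_s|\lesssim l^2$. One integration by parts in the same integral improves this to $|b_s|\lesssim l^4/\mu$, and then $|b-1|\lesssim l^4/\mu$. Moreover $r|K|^{-1/2}=\kappa^{-1/2}(1+O(l/\mu))$ on $Z_\circ$. By \eqref{eq:data},
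\begin{align*}
f_U&=\kappa^{-1/2}e^{\pm i\Phi}\big(1+O(l^4/\mu)\big)S_{lm},\\
g_U&=\kappa^{-1/2}e^{\pm i\Phi}\big(-i(1+r^{-2})Q+O(l^4)\big)S_{lm},
\end{align*}
and the errors obey the same bounds after one derivative in $s$.

We first treat the errors. Suppose that $\psi$ and $\psi_s$ are bounded and supported in $|s-s_j|\le2\delta$. Then $\|e^{\pm i\Phi}\psi S_{lm}\|_{H^{-1}}\lesssim\mu_j^{-1}$, by integration by parts. If $\psi$ depends only on $s$, then also $\|e^{\pm i\Phi}\psi S_{lm}\|_{H^1}\lesssim\mu_j$. By interpolation, the errors near $s_j$ have norm $\lesssim l^4\kappa^{-1/2}\mu_j^{-1/2}$ in $\cH$, and norm $\lesssim l^4\kappa^{-1/2}\mu_j^{-1}$ in $L^2\times H^{-1}$. Since $\mu_j\approx\kappa/\rho_j$, their contribution to $q(u_j,U)$ is bounded by a constant times each of
\[
l^4w_j\|u_j\|_{\cH}\qquad\text{and}\qquad l^4\kappa^{-1}(\rho_j/\kappa)^{1/2}E_j^{1/2}.
\]
These are acceptable for the two claims, by \eqref{eq:schur} and by Cauchy--Schwarz respectively.

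After an integration by parts, the main term of $q(u_j,U)$ is
\[
\frac i2\kappa^{-1/2}\int\big[g_j\mp\pd_s((1+r^{-2})f_j)\big]e^{\mp i\Phi}\bar S_{lm}\,ds\,d\sigma .
\]
Let $\xi=k/2$ if $\circ=H$, and $\xi=\omega$ if $\circ=I$. Then $\Phi-\xi r_*$ is independent of $\omega$, and its $s$-derivatives are $O(l)$ on the side in question. Define a function $P_j$ of $r_*$, with values in $H^{-1}(\Sph)$, by
\[
P_j\,dr_*=\big[g_j\mp\pd_s((1+r^{-2})f_j)\big]e^{\mp i(\Phi-\xi r_*)}ds .
\]
The sum of the main terms is $\lesssim l\kappa^{-1/2}\|\sum_j\hat P_j(\pm\xi)\|$, where $j$ runs over the remote indices and the norm is that of $H^{-1}(\Sph)$. Near $s_j$ the map $s\mapsto\rho_jr_*$ is a uniformly smooth change of variable. Hence
\begin{equation}\label{eq:Pj}
\int\frac{\|\hat P_j(\xi)\|^2}{\rho_j+|\xi|}\,d\xi\lesssim l^2\|u_j\|_{\cH}^2,\qquad\int\|\hat P_j(\xi)\|^2d\xi\lesssim E_j .
\end{equation}

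On the block $[\kappa]=2^n$ the set of remote indices is fixed, and they satisfy $\rho_j\le2^n$. The supports of the $P_j$ have bounded overlap, so Plancherel's theorem gives the second claim.

For the first claim, choose $\vartheta\in C_c^\infty(\R)$ with small support and $|\hat\vartheta|\ge1$ on $[-2,2]$. The convolutions of the $P_j$ with $2^n\vartheta(2^n\cdot)$ still have supports of bounded overlap when $\rho_j\le2^n$. The main terms therefore contribute at most a constant times
\[
l^2\sum_j\sum_{2^n\ge\rho_j}2^{-n}\int|\hat\vartheta(2^{-n}\xi)|^2\|\hat P_j\|^2d\xi\lesssim l^2\sum_j\int\frac{\|\hat P_j\|^2}{\rho_j+|\xi|}\,d\xi .
\]
Now apply \eqref{eq:Pj}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $u\in\cD$ and put
\[
z_j=\frac{\omega-mh_j}{\rho_j}=\frac{r_j^2}{r_j^2+1}\,Q(s_j).
\]
The solution $\Theta_{s_j}u_j$ has amplitudes $\Theta(z_j)c_\bullet[u_j]$. So \eqref{eq:rep} gives the identity
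\begin{equation}\label{eq:key}
\|c[u]\|^2=\sum_jq(\Theta_{s_j}u_j,u)+\int_\Omega\sum_\bullet b_\bullet\overline{c_\bullet[u]},
\end{equation}
where
\[
b_\bullet=\sum_j\big(1-\epsilon_\bullet\Theta(z_j)\big)c_\bullet[u_j].
\]
By Lemma~\ref{lem:hilbert}, the $j$-th term of the first sum in \eqref{eq:key} involves $u$ only on $|s-s_j|\le2\delta$, and that sum is $O(\|u\|^2_{\cH})$.

We claim that $\|b\|\lesssim\|u\|_{\cH}$. We estimate the terms of $b_\bullet$ by \eqref{eq:pair}, in three cases.

\emph{Case 1: $|Q(s_j)|\le\eta N$.} Here $\mu_j\approx N$, and the term is negligible by Lemma~\ref{lem:modes}(b).

\emph{Case 2: $\epsilon_\bullet Q(s_j)>\eta N$.} Here $|z_j|\approx\mu_j$, so $1-\epsilon_\bullet\Theta(z_j)=O(\mu_j^{-10})$. The term is negligible by Lemma~\ref{lem:modes}(a).

\emph{Case 3: $\epsilon_\bullet Q(s_j)<-\eta N$.} Here the frequency is superradiant, and $j$ is not remote at $\bullet$. If $j$ is not remote at $\circ$ either, then $\mu_j\approx N$ and the term is negligible by Lemma~\ref{lem:modes}(c). On the other hand, at a superradiant frequency every $j$ remote at $\circ$ falls into Case 3. For these $j$ we have $1-\epsilon_\bullet\Theta(z_j)=2+O(\mu_j^{-10})$. Up to negligible terms, their sum has modulus $O(\cT^{1/2}|\Sigma_\circ|)$. By Proposition~\ref{prop:T} and Lemma~\ref{lem:remote}, its squared norm over the superradiant frequencies is
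\[
\lesssim\sum_{l,m}e^{-cl}l^C\|u\|^2_{\cH}\lesssim\|u\|_{\cH}^2 .
\]

This proves the claim. Since $\|c[u]\|$ is finite, \eqref{eq:key} now gives $\|c[u]\|\lesssim\|u\|_{\cH}$. For $v\in\cD$ it follows that
\[
|q(u,v)|\le\|c[u]\|\,\|c[v]\|\lesssim\|c[u]\|\,\|v\|_{\cH},
\]
so $\|u\|_{\cH}\lesssim\|c[u]\|$ by \eqref{eq:dual}. Thus $\cR_+$ extends to an injective map $\cH\to\cX$ with closed range, and it is onto by Lemma~\ref{lem:dense}. It intertwines the wave group with translation in $\tau$. The statement for $\cR_-$ follows from the isometry $(t,\varphi)\mapsto(-t,-\varphi)$, which preserves the norm of $\cH$. \qed

\section{Finite energy}\label{sec:energy}

In this section we first show that the energy alone cannot be used, and then prove that the corrected energy can.

\subsection{Proof of Theorem~\ref{thm:only}}
Fix a compact segment of a null bicharacteristic. Parametrize it by $t$, and let $s(t)$ be its position and $\xi(t)$ its spatial covector, measured on the cylinder. The Gaussian beam construction \cite{Ra} (see \cite{Sb} for its use on black holes) gives solutions $u_n\in\cD$ whose data concentrate on this curve at frequency $n\xi(t)$ as $n\to\infty$.

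In the notation of Section~\ref{sec:ends}, on the characteristic set we have
\[
(G^{0\beta}\xi_\beta)^2=(G^{0i}\xi_i)^2-G^{00}G^{ij}\xi_i\xi_j\approx|\xi|^2 .
\]
So to leading order $ig$ is a real multiple of $f$, the factor being of size $n|\xi|$. For large $n$ the squared norm of $u_n$ at time $t$ is therefore comparable to
\[
|q(u_n,u_n)|\,w(s(t))^2\,|n\xi(t)|^{2\alpha-1},
\]
with constants independent of the segment. Since $q$ is conserved, the hypothesis implies that $w^2|\xi|^{2\alpha-1}$ is comparable to a constant along every null bicharacteristic.

In the equatorial plane the characteristic equation is $\xi_s^2=Q^2-(m-\omega)^2$. For $\omega=m=1$ we get $|\xi|\approx Q=1/\rho$. For $\omega=1$ and $m=2$, which is the superradiant threshold, we get $|\xi|\approx Q=x+2$. In both cases $\xi_s$ never vanishes, so the curve passes through every value of $s$. The first curve gives $w^2\approx\rho^{2\alpha-1}$ on $\R$, and the second gives $w\approx1$ for $s\le0$. Hence $\alpha=1/2$ and $w\approx1$. \qed

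\subsection{Proof of Theorem~\ref{thm:energy}}
Since $E_T(u)=q(i\pd_tu,u)$, the identity \eqref{eq:ET} follows from Proposition~\ref{prop:rep}. By Lemma~\ref{lem:dense} and orthogonality, it suffices to show that
\[
D=E(u)+|m|\,\|\chi u\|_{\cH}^2\quad\text{and}\quad B=\int_\Omega\big((|\omega|+|m|)|c_H|^2+|\omega||c_I|^2\big)
\]
are comparable, uniformly in $m$, when $u\in\cD$ has azimuthal number $m$. For $m=0$ this is \eqref{eq:ET}, so let $m\ne0$.

We have $|m|\,\|u_j\|^2_{\cH}\lesssim E_j/\rho_j$. Thus translating $\chi$ changes $D$ only by a bounded factor. Next, $E-E_T=\operatorname{Re}\int hg\,\overline{\pd_\varphi f}\,ds\,d\sigma$, and $h/\rho\to0$ as $s\to\infty$. After translating $\chi$ far enough to the right, \eqref{eq:E} gives
\begin{equation}\label{eq:EET}
|E-E_T|\le C|m|\,\|\chi u\|^2_{\cH}+E/2 .
\end{equation}

We need one more barrier. Choose $X_0\ge24$ with $\chi=0$ for $x\ge X_0/2$, and then choose $\varepsilon\ll X_0^{-2}$. Let $|\omega|\le\varepsilon l$. On $X_0\le x\le l/(X_0|\omega|)$ we have $|Q|\le(3/X_0+2\varepsilon)l$, and hence $-p\ge\beta^2$ with $\beta=(3l+2)/4\ge5/4$. By \eqref{eq:tunnel},
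\begin{equation}\label{eq:lowT}
\cT^{1/2}\lesssim(X_0^2|\omega|/l)^\beta\lesssim e^{-cl}|\omega|^{5/4}.
\end{equation}
We apply Lemma~\ref{lem:barrier}(c) on this interval, and continue beyond it as in the proof of Lemma~\ref{lem:modes}(c). This gives two bounds for $|\omega|\le\varepsilon l$:
\begin{enumerate}
\item[(i)] For $x\le2X_0$, the mode $Y_I$ satisfies Lemma~\ref{lem:modes}(a) with an additional factor $e^{-cl}|\omega|^{5/4}$.
\item[(ii)] For $2X_0\le x\lesssim l/|\omega|$, the mode $Y_H$ satisfies $|y|+|y_s|\lesssim e^{-cl}x^{-5/4}$.
\end{enumerate}

\emph{Proof that $D\lesssim B$.} Let $v\in\cD$ have azimuthal number $m$ and data supported in $x\le X_0/2$. We claim that
\[
\int_\Omega\frac{|m|}{|\omega|}\,|c_I[v]|^2\lesssim\|v\|^2_{\cH}.
\]
For $|\omega|\ge\varepsilon l$ this follows from Theorem~\ref{thm:main}. For $|\omega|\le\varepsilon l$, the pieces of $v$ that are not remote give negligible terms by (i), even after multiplication by $|m/\omega|^{1/2}$. The remaining pieces are remote at $H$, and are controlled by \eqref{eq:lowT} and Lemma~\ref{lem:remote}. This proves the claim.

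By \eqref{eq:rep} and Cauchy--Schwarz, $|m|^{1/2}|q(u,v)|\lesssim B^{1/2}\|v\|_{\cH}$. So $|m|\,\|\chi u\|^2_{\cH}\lesssim B$ by \eqref{eq:dual}. Since $|E_T|\le B$, \eqref{eq:EET} gives $D\lesssim B$.

\emph{Proof that $B\lesssim D$.} Let $\Omega'$ consist of the superradiant frequencies together with those for which $|\omega|\le\varepsilon l$. We claim that
\begin{equation}\label{eq:last}
|m|\int_{\Omega'}|c_H[u]|^2\lesssim D .
\end{equation}
Fix $j_0$ so large that each $j\ge j_0$ has $x_j\ge4X_0$ and is remote at $I$ whenever $\varepsilon l\le|\omega|\le l/2$. The contribution of $\sum_{j<j_0}u_j$ is controlled by Theorem~\ref{thm:main}. If $j\ge j_0$ is not remote, then $|\omega|\le\varepsilon l$, and (ii) and \eqref{eq:pair} give
\[
|c_H[u_j]|\lesssim e^{-cl}\rho_j^{1/4}E_j^{1/2}.
\]
These terms contribute $O(E)$. The bound $\cT\lesssim e^{-cl}|\omega|^{5/2}$ holds on all of $\Omega'$, by \eqref{eq:lowT} and Proposition~\ref{prop:T}. By the second estimate of Lemma~\ref{lem:remote}, the remote pieces with $j\ge j_0$ contribute
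\[
\lesssim\sum_l\sum_{2^n\le l}e^{-cl}l^C2^{5n/2}2^{-n}E\lesssim E .
\]
This proves \eqref{eq:last}.

In \eqref{eq:ET} the integrand can be negative only in the horizon term at superradiant frequencies, where $|\omega|\le|m|$. Hence \eqref{eq:EET} and \eqref{eq:last} give $\int_\Omega|\omega|(|c_H|^2+|c_I|^2)\lesssim D$. Off $\Omega'$ we have $|m|\le l\lesssim|\omega|$, so $B\lesssim D$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:S}]
The first statement follows from Theorems~\ref{thm:main} and~\ref{thm:energy}. By Proposition~\ref{prop:T}, the past amplitudes of $c_HY_H+c_IY_I$ are uniformly bounded linear functions of $(c_H,c_I)$. By density they describe $\cR_-u$ for every $u\in\cH$. If both radiation fields vanish at the end $\bullet$, then for almost every frequency this solution of \eqref{eq:radial} has $A_\bullet=0$, and so is zero. Thus $\cR_+u=0$, and $u=0$.
\end{proof}

\end{document}
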